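\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\defn}[1]{\emph{#1}}
\newcommand{\defs}{\stackrel{\mathrm{def}}{=}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\Sy}{\mathfrak{S}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\spp}{\mathsf{p}}
\def\NC{\operatorname{\bf NC}}
\def\rk{\operatorname{rk}}
\def\Fac{\operatorname{Fac}}
\def\ch{\operatorname{ch}}
\def\Hilb{\operatorname{Hilb}}
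\def\LL{\operatorname{LL}}

\title[Rank enumeration and Macdonald polynomials]{The Rank Enumeration of Non-Crossing Partitions for Reflection Groups via Jack and Macdonald Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a single closed formula for the number of multi-chains with prescribed ranks in the poset of $m$-divisible non-crossing partitions of any irreducible finite Coxeter group, or well-generated complex reflection group. The generating function is a Jack polynomial whose shape and (negative) parameter are read off from the degrees of the group. This yields the Fu\ss--Narayana numbers and Chapoton's triangles in all types at once. The proof maps the orbit space of the group to the Hilbert scheme of points in the plane, and it produces a Schur positive $q$-analogue in terms of a Macdonald polynomial. For real groups, we show that the same Macdonald polynomial gives the Hilbert series of the invariant mixed derivation differential forms.
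\end{abstract}

\maketitle

\section{Introduction}

Counting chains is one of the oldest themes in the study of non-crossing partitions. Kreweras~\cite{Kre} determined the number of multi-chains in the lattice of non-crossing partitions of $\{1,2,\ldots,n\}$. Edelman~\cite{Ed} refined this by prescribing the ranks of the members of the chain, and he did so in the more general poset of $m$-divisible non-crossing partitions. The answer is a product of binomial coefficients. Krattenthaler and M\"uhle~\cite{KM} extended Edelman's formula to certain parabolic non-crossing partitions, and deduced Chapoton's $M$-, $F$- and $H$-triangle in that setting.

Edelman's poset is the type-$A$ member of Armstrong's family $\NC^{(m)}(W)$~\cite{Ar}, where $W$ is an irreducible finite Coxeter group or, more generally, an irreducible well-generated complex reflection group. For every $W$, the total number of multi-chains is a product over the degrees $d_1\le\cdots\le d_n=h$ of $W$~\cite{Ch,Be}. Once ranks are prescribed, the known answers depend on the type. There is a product in type $B$~\cite{Re,Ar}, a sum of products in type $D$~\cite{AR,KMu}, and there are computer calculations for the exceptional real groups~\cite{Kra1,Kra2}.

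This is so even for chains with one element, which are counted by the Fu\ss--Narayana numbers. To our knowledge, these have been expressed through the degrees alone only for the \defn{coincidental} groups, whose degrees form an arithmetic progression. For the other groups one has sums over the intersection lattice~\cite{At}, and the partial factorisations of Fomin and Reading~\cite{FR}, which involve ``levels'' of the exponents and correction factors tabulated type by type.

In this article we give one formula for all $W$. We assume throughout that $n\ge2$. Our starting point is that the \defn{codegrees} $d_i^*\defs h-d_i$ always consist of at most two arithmetic progressions with the same difference:
\begin{equation}\label{eq:shape}
 0,\,a,\,\ldots,\,(r-1)a\qquad\text{and}\qquad b,\,b+a,\,\ldots,\,b+(r'-1)a,
\end{equation}
where $r\ge r'\ge0$ and $r+r'=n$; see Table~\ref{tab}. Let $\lambda$ be the partition whose columns have lengths $r$ and $r'$. If rows and columns are numbered from $0$, then the codegrees are the numbers $ia+jb$, where $(i,j)$ runs through the cells of $\lambda$.

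\begin{table}[ht]
\centering\small
\begin{tabular}{l|c|l|c|c|c}
$W$ & $h$ & codegrees & $(r,r')$ & $a$ & $b$\\ \hline
coincidental & & $0,a,\ldots,(n-1)a$ & $(n,0)$ & $a$ & any $b\ge1$\\
$G(e,e,n)$, $n\ge3$ & $(n-1)e$ & $0,e,\ldots,(n-2)e;\ h-n$ & $(n-1,1)$ & $e$ & $h-n$\\
$F_4$ & 12 & $0,4;\ 6,10$ & $(2,2)$ & 4 & 6\\
$H_4$ & 30 & $0,10;\ 18,28$ & $(2,2)$ & 10 & 18\\
$E_6$ & 12 & $0,3,6;\ 4,7,10$ & $(3,3)$ & 3 & 4\\
$E_7$ & 18 & $0,4,8,12,16;\ 6,10$ & $(5,2)$ & 4 & 6\\
$E_8$ & 30 & $0,6,12,18;\ 10,16,22,28$ & $(4,4)$ & 6 & 10\\
$G_{24}$ & 14 & $0,8;\ 10$ & $(2,1)$ & 8 & 10\\
$G_{27}$ & 30 & $0,18;\ 24$ & $(2,1)$ & 18 & 24\\
$G_{29}$ & 20 & $0,8,16;\ 12$ & $(3,1)$ & 8 & 12\\
$G_{33}$ & 18 & $0,6,12;\ 8,14$ & $(3,2)$ & 6 & 8\\
$G_{34}$ & 42 & $0,12,24,36;\ 18,30$ & $(4,2)$ & 12 & 18
\end{tabular}
\medskip
\caption{The irreducible well-generated groups. Here $e\ge2$ and $G(2,2,n)=D_n$. The coincidental groups are $A_n$, $G(e,1,n)$ (including $B_n$), the groups of rank~$2$, $H_3$, $G_{25}$, $G_{26}$ and $G_{32}$.}
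\label{tab}
\end{table}

Let $\FF_W(X)$ be the symmetric function in $X=(x_1,x_2,\ldots)$ that counts the length-additive factorisations of a Coxeter element by the lengths of the factors. It encodes the flag $f$-vector of the non-crossing partition lattice of $W$. Let $J_\lambda^{(\alpha)}$ be the integral form of the Jack polynomial. Square brackets denote plethystic substitution, and $(x)_k=x(x+1)\cdots(x+k-1)$.

\begin{theorem}\label{thm:main}
For every irreducible well-generated reflection group $W$,
\begin{equation}\label{eq:main}
 \FF_W(X)=\frac{a^n}{|W|}\,J_\lambda^{(-b/a)}\Bigl[\frac ha X\Bigr].
\end{equation}
Explicitly, let $m,l\ge1$, and let $s_1,\ldots,s_{l+1}\ge0$ be integers with sum $n$. The number of multi-chains $\pi_1\le\cdots\le\pi_l$ in $\NC^{(m)}(W)$ with $\rk(\pi_i)=s_1+\cdots+s_i$ for all $i$ is
\begin{equation}\label{eq:count}
 \frac{a^n}{|W|}\sum_{j=0}^{r'}\gamma_j\sum_{j_1+\cdots+j_{l+1}=j}\ \prod_{i=1}^{l+1}\binom{\kappa_i}{j_i}\binom{\kappa_i}{s_i-j_i},
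\end{equation}
where $\kappa_1=h/a$, $\kappa_2=\cdots=\kappa_{l+1}=mh/a$, and
\begin{equation}\label{eq:gamma}
 \gamma_j=\frac{r'!}{(r'-j)!}\,(n-2j)\,(r-j-1)!\,\Bigl(\frac ba\Bigr)_{r'-j}\Bigl(r-j+1-\frac ba\Bigr)_{j}.
\end{equation}
If $n=2j$, then $(n-2j)(r-j-1)!$ is to be read as $1$.
\end{theorem}

In type $A$ the sum has one term, and we get Edelman's formula, which is the case $t=1$ of \cite[Theorem~1.1]{KM}. For real $W$, each individual number in \eqref{eq:count} could be extracted from the case-by-case results quoted above. What is new is that they all come from one Jack polynomial.

That Jack polynomial is the limit of a Macdonald polynomial. With $\widetilde H_\lambda$ the modified Macdonald polynomial and $\omega$ the usual involution on symmetric functions, we put
\[
 H_W(X;q)\defs\widetilde H_\lambda(X;q^b,q^a),\qquad
 \FF_W(X;q)\defs\frac{\omega H_W\bigl[X(1-q^h);q\bigr]}{q^{d_1^*+\cdots+d_n^*}\prod_{i=1}^n(1-q^{d_i})}.
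\]

\begin{theorem}\label{thm:q}
The coefficients of $\FF_W(X;q)$ in the Schur basis are Laurent polynomials with non-negative integer coefficients, and $\FF_W(X;1)=\FF_W(X)$. More generally, $\FF_W(X;e^{2\pi\mathrm{i}j/h})$ counts those factorisations of the Coxeter element $c$ which are fixed under conjugation by $c^j$.
\end{theorem}

The polynomial $H_W$ also settles a problem in invariant theory. Let $V$ be the reflection representation of $W$. Molchanov speculated that, for real $W$, the Hilbert series of $(\CC[V]\otimes\wedge V\otimes\wedge V^*)^W$ obeys a product formula in the exponents. Reiner, Shepler and Sommers~\cite{RSS} proved such a formula for the coincidental groups and showed that it fails in general. They treated the remaining groups by a separate formula for the infinite family and by tables. By Molien's theorem, the following gives the series for all real groups.

\begin{theorem}\label{thm:molien}
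For every irreducible finite Coxeter group $W$,
\[
 \frac1{|W|}\sum_{w\in W}\frac{\det(1-sw)\det(1-tw)}{\det(1-qw)}
 =\frac{H_W[\,1+st-qs-qt\,;q]}{\prod_{i=1}^n(1-q^{d_i})}.
\]
\end{theorem}

The proofs rest on one construction. The tangent spaces of $V/W$ are commutative algebras of dimension $n$, and we show that these are generated by two elements. This gives a map from $V/W$ to the Hilbert scheme of $n$ points in the plane, along which we pull back Haiman's Procesi bundle~\cite{Ha}. The result is compared with the fibres of the Lyashko--Looijenga map, which Bessis~\cite{Be} identified with factorisations of $c$. Those fibres were used earlier by Ripoll~\cite{Ri} and Douvropoulos~\cite{Do} to count special kinds of factorisations. That Jack polynomials are related to Hilbert schemes goes back to Nakajima~\cite{Na}. Apart from the results that we quote, we use the classification of reflection groups only for Table~\ref{tab} and Proposition~\ref{prop:plane}.

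Section~\ref{sec:prelim} collects the results that we need, and Section~\ref{sec:hilb} constructs the map to the Hilbert scheme. Theorems~\ref{thm:main} and~\ref{thm:q} are proved in Section~\ref{sec:rank}. In Section~\ref{sec:M} we compute Chapoton's triangles and explain where levels come from. Theorem~\ref{thm:molien} is proved in Section~\ref{sec:inv}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Non-crossing partitions}

Let $\ell$ be the reflection length on $W$, and write $w\le w'$ if $\ell(w)+\ell(w^{-1}w')=\ell(w')$. Fix a \defn{Coxeter element} $c$, that is, an $e^{2\pi\mathrm{i}/h}$-regular element of $W$. It has length $n$. For a sequence $\bs=(s_1,\ldots,s_k)$ of non-negative integers with sum $n$, let
\[
 \Fac(\bs)\defs\bigl\{(w_1,\ldots,w_k)\in W^k\mid w_1\cdots w_k=c,\ \ell(w_i)=s_i\text{ for all }i\bigr\}.
\]
The move $(w,w')\mapsto(ww'w^{-1},w)$ shows that $|\Fac(\bs)|$ is symmetric in the $s_i$. We define $\FF_W(X)$ as the homogeneous symmetric function of degree $n$ in which $x_1^{s_1}\cdots x_k^{s_k}$ has coefficient $|\Fac(\bs)|$. Chapoton's formula (\cite{Ch}, \cite[Section~13]{Be}) states that, for every $k\ge1$,
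\begin{equation}\label{eq:chapoton}
 \sum_{s_1+\cdots+s_k=n}|\Fac(\bs)|=\frac1{|W|}\prod_{i=1}^n(kh-d_i^*).
\end{equation}
Recall also that $|W|=d_1\cdots d_n$.

The poset $\NC^{(m)}(W)$ consists of the length-additive factorisations $(w_0;w_1,\ldots,w_m)$ of $c$. Such an element lies below $(w_0';w_1',\ldots,w_m')$ if $w_i'\le w_i$ for $1\le i\le m$, and its rank is $\ell(w_0)$.

A multi-chain $\pi_1\le\cdots\le\pi_l$ amounts to the element $\pi_1=(w_0;w_1,\ldots,w_m)$, together with a length-additive factorisation of each of $w_1,\ldots,w_m$ into $l$ factors; see \cite{Ar,KMu}. Each rank jump $s_2,\ldots,s_{l+1}$ is the total length of $m$ of these factors. Hence the number of multi-chains in Theorem~\ref{thm:main} is the coefficient of $x_1^{s_1}\cdots x_{l+1}^{s_{l+1}}$ in
\begin{equation}\label{eq:chains}
 \FF_W\bigl[x_1+m(x_2+\cdots+x_{l+1})\bigr].
\end{equation}

\subsection{The Lyashko--Looijenga map}

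Let $\OO\defs\CC[V]^W=\CC[f_1,\ldots,f_n]$ with $\deg f_i=d_i$, and let $U\defs V/W$. The $W$-invariant polynomial vector fields on $V$ descend to vector fields on $U$ that are tangent to the discriminant $\{\Delta=0\}$. They form a free $\OO$-module with a homogeneous basis $\theta_1,\ldots,\theta_n$, where $\theta_j$ raises degrees by $d_j^*$, and $\det(\theta_jf_i)$ is a non-zero constant multiple of $\Delta$; see \cite[Chapter~6]{OT}.

We have $d_{n-1}<h$, and $\Delta$ is monic of degree $n$ in $f_n$ \cite[Theorem~2.4]{Be}. For $y\in U$, let $\LL(y)\in\CC^n/\Sy_n$ be the multiset of roots $u_1,\ldots,u_n$ of the polynomial
\[
 z\longmapsto\Delta\bigl(f_1(y),\ldots,f_{n-1}(y),f_n(y)-z\bigr).
\]
Scaling $V$ by $\zeta$ multiplies these roots by $\zeta^h$. Up to a sign and a translation of the roots, $\LL$ is the Lyashko--Looijenga map of Bessis. We use the following results of \cite[Sections~5--7]{Be}; see \cite{Do} for a detailed account, which also completes the proof of (L1).

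\begin{enumerate}
\item[(L1)] The map $\LL\colon U\to\CC^n/\Sy_n$ is finite.
\item[(L2)] If $y$ is the image of $v\in V$, then the multiplicity of $0$ in $\LL(y)$ is the codimension of the fixed space of the stabiliser of $v$.
\item[(L3)] If a multiset consists of distinct numbers with multiplicities $s_1,\ldots,s_k$, then its fibre under $\LL$ is in bijection with $\Fac(\bs)$. Under this bijection, scaling by $e^{2\pi\mathrm{i}/h}$ acts as simultaneous conjugation by $c$ or $c^{-1}$.
\end{enumerate}
The last sentence is the compatibility of the bijection with the Hurwitz action, applied to the full twist.

\subsection{Jack and Macdonald polynomials}

We follow \cite{Mac}, and write $\se_k,\sh_k,\spp_k$ for the elementary, complete and power sum symmetric functions. In plethystic brackets, $q,s,t$ and the $x_i$ are variables, while numbers are scalars. For instance, $[\kappa X]$ means $\spp_k\mapsto\kappa\spp_k$, and $[X(1-q^h)]$ means $\spp_k\mapsto(1-q^{kh})\spp_k$. If $G$ is homogeneous of degree $n$, then $G[-X]=(-1)^n\omega G$.

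The integral form $J_\lambda(X;q,t)$ of the Macdonald polynomial has coefficients that are polynomials in $q$ and $t$. It satisfies
\begin{align}
 \widetilde H_\lambda\bigl[X(1-t^{-1});q,t\bigr]&=t^{\sum_{(i,j)\in\lambda}i}\,J_\lambda(X;q,t^{-1}),\label{eq:HJ}\\
 J_\lambda^{(\alpha)}(X)&=\lim_{t\to1}\frac{J_\lambda(X;t^\alpha,t)}{(1-t)^n}.\label{eq:limit}
\end{align}
The limit exists for all $\alpha>0$ \cite[VI.10]{Mac}, so the coefficients of $J_\lambda(X;q,t)$ vanish to order $n$ at $(1,1)$. Therefore \eqref{eq:limit} holds for all real $\alpha$, with a left-hand side that is polynomial in $\alpha$. For a scalar $z$ we have \cite[VI.10]{Mac}
\begin{equation}\label{eq:eval}
 J_\lambda^{(\alpha)}[z]=\prod_{(i,j)\in\lambda}(z-i+\alpha j).
\end{equation}
Finally, for $\lambda$ with columns of lengths $r\ge r'$ and $\gamma_j$ as in \eqref{eq:gamma},
\begin{equation}\label{eq:JJ}
 J_\lambda^{(-b/a)}=\sum_{j=0}^{r'}\gamma_j\,\se_{n-j}\,\se_j .
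\end{equation}
This is the Jack case of the two-row formula of Jing and J\'ozefiak~\cite{JJ}, transposed by the duality of \cite[VI.10]{Mac} and written for the integral form.

\subsection{The Procesi bundle}

Let $\Hilb^n$ be the Hilbert scheme of ideals of colength $n$ in $\CC[\xi,\eta]$. It carries the tautological bundle of algebras $\mathcal B$, with fibre $\CC[\xi,\eta]/I$ at $I$. The ideal $I_\lambda$ is spanned by the monomials $\xi^i\eta^j$ with $(i,j)\notin\lambda$. We write $\ch_q$ for the graded Frobenius characteristic of an $\Sy_n$-module.

\begin{theorem}[Haiman~\cite{Ha}]\label{thm:haiman}
On $\Hilb^n$ there is a torus-equivariant vector bundle $\mathcal P$ of commutative algebras with an $\Sy_n$-action, which has the following properties.
\begin{enumerate}
\item[(i)] Every fibre is a regular representation of $\Sy_n$.
\item[(ii)] As an algebra, $\mathcal P$ is generated by the images of equivariant homomorphisms $\iota_1,\ldots,\iota_n\colon\mathcal B\to\mathcal P$, which are permuted by $\Sy_n$. At a radical ideal, the fibre is the algebra of functions on the orderings of the $n$ points, and $\iota_i$ is evaluation at the $i$-th point.
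\item[(iii)] The fibre at $I_\lambda$ has bigraded Frobenius characteristic $\widetilde H_\lambda(X;q,t)$, where $t$ and $q$ record the degrees in $\xi$ and $\eta$, respectively. Its sign representation has the bidegree of $\prod_{(i,j)\in\lambda}\xi^i\eta^j$.
\end{enumerate}
\end{theorem}

We also need the theorem of Evain~\cite{Ev} (see also \cite{MS}): given positive degrees for $\xi$ and $\eta$, the homogeneous ideals with a fixed Hilbert series form a connected subset of $\Hilb^n$.

\section{From the orbit space to the Hilbert scheme}\label{sec:hilb}

Let $A$ be the $\OO$-module of polynomial vector fields on $U$. It has the basis $\partial_i=\partial/\partial f_i$, and we grade it by $\deg\partial_i\defs d_i^*$. For an $\OO$-module $G$ and $y\in U$, we denote the fibre of $G$ at $y$ by $G_y$.

\begin{lemma}\label{lem:E}
There is an endomorphism $\mathsf E$ of $A$ of degree $h$ whose image is the module of invariant vector fields, and such that $\mathsf E-f_n\,\mathrm{id}$ is a matrix independent of $f_n$. For every $y\in U$, the operator $\mathsf E(y)$ is diagonalisable, with eigenvalues $\LL(y)$.
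\end{lemma}

\begin{proof}
The entry $\theta_jf_i$ has degree $h+d_i-d_j<2h$. Hence the matrix $(\theta_jf_i)$ equals $f_nB_1+B_0$, with $B_0$ and $B_1$ independent of $f_n$. Since $\Delta$ is monic of degree $n$, the determinant of $B_1$ is a non-zero constant. Put $\mathsf E\defs f_n\,\mathrm{id}+B_0B_1^{-1}$, so that $\det\mathsf E=\Delta$.

Subtracting $z$ from $\mathsf E$ has the same effect as subtracting $z$ from $f_n$. Thus the eigenvalues are as claimed, and it suffices to compare the two multiplicities of the eigenvalue $0$. Let $y$ be the image of $v$, and let $Z$ be the fixed space of the stabiliser of $v$. By interpolation and averaging, the values at $v$ of the invariant vector fields fill $Z$, and the differentials at $v$ of the invariant polynomials restrict to all linear forms on $Z$. So $\mathsf E(y)$ has rank $\dim Z$. By (L2), the algebraic multiplicity of $0$ is $n-\dim Z$.
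\end{proof}

Let $K\subset U$ be the hypersurface on which two of the roots $u_i$ coincide. The product in the next lemma is that of Saito and Dubrovin~\cite{Sa,Du} for real groups, and of Kato, Mano and Sekiguchi~\cite{KMS} in general. We include a short proof of what we need.

\begin{lemma}\label{lem:product}
Outside $K$, the roots $u_1,\ldots,u_n$ are local coordinates. The rule
\[
 (\theta\cdot\theta')(u_i)=\theta(u_i)\,\theta'(u_i)\qquad(1\le i\le n)
\]
turns $A$ into a graded commutative $\OO$-algebra with unit $\partial_n$. The operator $\mathsf E$ is multiplication by the element $E\defs\mathsf E\partial_n$.
\end{lemma}

\begin{proof}
Outside $K$, the $u_i$ are locally holomorphic, with $\partial_nu_i=1$. A level set $\{u_i=z\}$ is a smooth branch of a translate of the discriminant, and the image of $\mathsf E-z$ is tangent to it. Hence $du_i\circ\mathsf E=u_i\,du_i$. The $du_i$ are non-zero and belong to distinct eigenvalues, so the $u_i$ are local coordinates. In these coordinates, $\mathsf E=\operatorname{diag}(u_i)$.

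Let $\theta\in A$ be homogeneous. We have to show that $C_\theta\defs\operatorname{diag}(\theta(u_i))$, which is well defined outside $K$, is polynomial. Its entries with respect to the $\partial_i$ are homogeneous. By Hartogs' theorem, it therefore suffices to extend $C_\theta$ holomorphically across a general point of $K$.

At such a point $K$ is smooth, and by (L1) exactly two roots coincide, say $u_1$ and $u_2$. Locally, the tangent bundle splits into the eigenlines for $u_3,\ldots,u_n$, on which there is nothing to prove, and a bundle of rank $2$. On the latter, write $\mathsf E=\sigma+N$ with $\sigma=(u_1+u_2)/2$. Then $N^2=\delta\defs(u_1-u_2)^2/4$, and
\[
 C_\theta=\theta(\sigma)+\frac{\theta(\delta)}{2\delta}\,N .
\]
The function $\delta$ is holomorphic and vanishes only on $K$, so $\theta(\delta)/\delta$ has at most a simple pole along $K$. On $K$, the operator $N$ is nilpotent, and it is diagonalisable by Lemma~\ref{lem:E}. So $N$ vanishes on $K$, and $C_\theta$ extends.

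We set $\theta\cdot\theta'\defs C_\theta\theta'$. The remaining assertions are clear in the coordinates $u_i$.
\end{proof}

In the simply-laced types, $A$ is the Jacobian algebra of the versal deformation of a simple plane curve singularity, which explains the next statement. For the other real groups, compare Givental's description of the spectrum of $A$ \cite{Gi}, \cite[Section~5.3]{He}. We give a direct proof that covers all groups.

\begin{proposition}\label{prop:plane}
The $\OO$-algebra $A$ is generated by two homogeneous elements of degrees $a$ and $b$. If $r'=0$, then the second one may be taken to be $0$.
\end{proposition}

\begin{proof}
For $A_n$, $G(e,1,n)$ and $G(e,e,n)$ with $n\ge3$, let $P(z)$ be
\[
 \prod_{i=0}^n(z-v_i)\quad(\text{where }v_0+\cdots+v_n=0),\qquad \prod_{i=1}^n(z-v_i^e),\qquad \frac1z\prod_{i=1}^n(z-v_i^e),
\]
respectively. As basic invariants we take the non-constant coefficients of the non-negative powers of $z$, together with $v_1\cdots v_n$ in the third case. Then $f_n$ is the coefficient of $z^0$.

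At a general point of $U$, we have $u_i=P(z_i)$, where the $z_i$ are the critical points of $P$, together with $0$ in the second case. Since $z_i$ is either critical or constant, $\theta(u_i)=(\theta P)(z_i)$. Hence the coordinate vector field for the coefficient of $z^k$ is the $k$-th power of the one for the coefficient of $z$, which has degree $a$. In the third case there is one further coordinate vector field, of degree $h-n=b$. This settles the infinite families. For the groups of rank $2$, and for $G_{24}$ and $G_{27}$, there is nothing to prove.

In the twelve remaining groups the codegrees are distinct. Let $\varepsilon_k$ be the basis vector of $A$ of degree $k$. Suppose that $k>0$ and $a+k$ are codegrees. The coefficient $g$ of $\varepsilon_{a+k}$ in $\varepsilon_a\varepsilon_k$ has degree $0$, so it is a constant. By \eqref{eq:shape} and the graded Nakayama lemma, it suffices to show that $g\ne0$.

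Choose a degree $d$ of $W$ as follows, and put $d'\defs d/\gcd(d,h)$.
\[
\begin{array}{c|ccccc|ccccc|cc}
W&H_3&G_{25}&G_{32}&G_{33}&E_7&G_{26}&G_{29}&G_{34}&E_6&E_8&F_4&H_4\\ \hline
d&6&9&24&10&14&12&12&30&5&14&8&20\\
d'&3&3&4&5&7&2&3&5&5&7&2&2
\end{array}
\]
By inspection, the positive codegrees are pairwise incongruent modulo $d$, and neither $a$ nor $k$ is divisible by $d$. Moreover, a positive codegree divisible by $d$ occurs only in the middle block.

Let $y\in U$ be the point at which the basic invariant of degree $d$ equals $1$ and the others vanish. It is fixed by the $d$-th roots of unity, so $A_y$ is graded modulo $d$. In $A_y$ we therefore have
\[
 \varepsilon_a\varepsilon_k=g\,\varepsilon_{a+k}+g'
\]
with a scalar $g'$, which is zero outside the middle block. By (L1), the multiset $\LL(y)$ contains a non-zero number, and it is stable under multiplication by the $d'$-th roots of unity.

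In the first block $d'=n$, and in the middle block $d'=n-1$. In both cases $\LL(y)$ consists of $n$ distinct numbers, so $A_y$ is the algebra of functions on $n$ points. The $d$-th roots of unity permute these points with one orbit of size $d'$ and, in the middle block, one fixed point. A non-zero homogeneous element of degree not divisible by $d$ vanishes at the fixed point, if there is one, and nowhere else. Thus $\varepsilon_a\varepsilon_k$ is non-zero, and in the middle block it is not a scalar. Hence $g\neq0$.

For $F_4$ and $H_4$ we have $d=2a$ and $h\equiv a\pmod d$. So $E(y)$ is a multiple of $\varepsilon_a$, and $\varepsilon_a^2$ is a scalar in $A_y$. As $E(y)$ is not nilpotent, $\varepsilon_a$ is a unit. Again $\varepsilon_a\varepsilon_k\ne0$, and $g\ne0$.
\end{proof}

Give $\xi$ and $\eta$ the degrees $a$ and $b$. Proposition~\ref{prop:plane} provides a graded surjection $\OO[\xi,\eta]\to A$. Since $A$ is free of rank $n$, this is a $\CC^*$-equivariant morphism
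\[
 \varphi\colon U\longrightarrow\Hilb^n\qquad\text{with}\qquad\varphi^*\mathcal B=A .
\]
Let $M$ be the graded $\OO$-algebra of global sections of $\varphi^*\mathcal P$. It is a free $\OO$-module of rank $n!$, and it comes with an $\Sy_n$-action and with homomorphisms $\iota_1,\ldots,\iota_n\colon A\to M$.

\begin{proposition}\label{prop:M}
For every local section $\theta$ of $A$, the polynomial $\prod_i(z-\iota_i\theta)$ is the characteristic polynomial of multiplication by $\theta$. Furthermore,
\begin{equation}\label{eq:chM}
 \ch_qM=\frac{H_W(X;q)}{\prod_{i=1}^n(1-q^{d_i})},
\end{equation}
and the sign component of $M$ is a free $\OO$-module on one generator of degree $D\defs d_1^*+\cdots+d_n^*$.
\end{proposition}

\begin{proof}
For $y\notin K$ the algebra $A_y$ is reduced, and the first assertion holds in $M_y$ by Theorem~\ref{thm:haiman}(ii). As $M$ is free, it holds everywhere.

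The ideal $\varphi(0)$ is homogeneous, and its quotient $A_0$ has Hilbert series $\sum_iq^{d_i^*}$. By \eqref{eq:shape}, the same is true for $I_\lambda$. The graded character of the fibres of $\mathcal P$ is locally constant on the set of homogeneous ideals. By Evain's theorem and Theorem~\ref{thm:haiman}(iii), we get $\ch_qM_0=H_W(X;q)$, with the sign representation in degree $D$. Finally, $M\cong M_0\otimes\OO$ as graded $\Sy_n$-modules.
\end{proof}

\section{Rank enumeration in $\NC^{(m)}(W)$}\label{sec:rank}

From now on we also write $u_i$ for the element $\iota_iE$ of $M$, which has degree $h$. By Lemma~\ref{lem:E} and Proposition~\ref{prop:M}, the elementary symmetric functions of these elements lie in $\OO$ and are the components of $\LL$. So, by (L1), $M$ is a finite module over the polynomial ring $\CC[u_1,\ldots,u_n]$. It is Cohen--Macaulay of dimension $n$, being free over $\OO$. Hence it is free over $\CC[u_1,\ldots,u_n]$. We put
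\[
 R\defs M/(u_1,\ldots,u_n)M .
\]
A graded $\Sy_n$-equivariant section $R\to M$ induces an isomorphism
\begin{equation}\label{eq:free}
 M\cong R\otimes\CC[u_1,\ldots,u_n],
\end{equation}
which respects the grading and the actions of $\Sy_n$ and of the $u_i$. We first compute the character of $R$, and then relate $R$ to factorisations.

\begin{lemma}\label{lem:R}
We have $\omega\ch_qR=q^D\FF_W(X;q)$, and $\FF_W(X;1)$ is the right-hand side of \eqref{eq:main}.
\end{lemma}

\begin{proof}
By \eqref{eq:free}, we have $\ch_qM=(\ch_qR)[X/(1-q^h)]$. Together with \eqref{eq:chM}, this gives the first claim. By \eqref{eq:HJ}, up to a power of $q$,
\[
 \ch_qR=\frac{J_\lambda\bigl[X\frac{1-q^h}{1-q^{-a}};\,q^b,q^{-a}\bigr]}{(1-q^{-a})^n}\ \prod_{i=1}^n\frac{1-q^{-a}}{1-q^{d_i}}.
\]
By \eqref{eq:limit}, as $q\to1$ this tends to
\[
 \frac{(-a)^n}{|W|}\,J_\lambda^{(-b/a)}\Bigl[-\frac haX\Bigr]=\frac{a^n}{|W|}\,\omega J_\lambda^{(-b/a)}\Bigl[\frac haX\Bigr].\qedhere
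\]
\end{proof}

Fix $\bs=(s_1,\ldots,s_k)$ with sum $n$. Choose distinct complex numbers $z_1,\ldots,z_k$, and let $\bz\in\CC^n$ list $z_j$ exactly $s_j$ times, for $j=1,\ldots,k$. Its stabiliser is the Young subgroup $\Sy_\bs$. Let $R^\bs$ be the sign component of $R$ with respect to $\Sy_\bs$. Its Hilbert series is $\langle\ch_qR,\se_{s_1}\cdots\se_{s_k}\rangle$, which is the coefficient of $x_1^{s_1}\cdots x_k^{s_k}$ in $\omega\ch_qR$. We let an $h$-th root of unity $\zeta$ act on elements of degree $j$ by $\zeta^j$.

\begin{proposition}\label{prop:fibre}
There is a surjection $R^\bs\to\bigoplus_yL_y$, where $y$ runs through $\LL^{-1}(\bz)$ and each $L_y$ is a line. It is equivariant for the $h$-th roots of unity, where $\zeta$ acts on the target as $\zeta^D$ times the permutation action on $\LL^{-1}(\bz)$. In particular, $\dim R^\bs\ge|\Fac(\bs)|$.
\end{proposition}

\begin{proof}
For a module $G$ over $\CC[u_1,\ldots,u_n]$, let $G(\bz)$ be its quotient by the maximal ideal of $\bz$. By \eqref{eq:free}, we have $M(\bz)\cong R$. This isomorphism respects the action of $\Sy_\bs$ and that of the $h$-th roots of unity, since the latter fix the $u_i$. By the Chinese remainder theorem, $M$ surjects onto $\bigoplus_yM_y$. Hence $M(\bz)$ surjects onto $\bigoplus_yM_y(\bz)$. We let $L_y$ be the $\Sy_\bs$-sign component of $M_y(\bz)$.

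By Lemma~\ref{lem:E}, we have $\prod_j(E-z_j)=0$ in $A_y$. Applying $\iota_i$, we get $\prod_j(u_i-z_j)=0$ in $M_y$. So $u_1,\ldots,u_n$ are simultaneously diagonalisable on $M_y$. Their joint eigenvalues are rearrangements of $\bz$, by Proposition~\ref{prop:M}, and $\Sy_n$ permutes the eigenspaces transitively. The eigenspace for $\bz$ is $M_y(\bz)$. Therefore $M_y$ is induced from the $\Sy_\bs$-module $M_y(\bz)$.

Now $M_y$ is a regular representation, so it contains the sign representation exactly once. By Frobenius reciprocity, $L_y$ is a line. It is spanned by the image of the generator of the sign component of $M$, which has degree $D$. This gives the action of $\zeta$. The last claim follows from (L3).
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:q}]
Fix $k$, and sum over all $\bs=(s_1,\ldots,s_k)$ with sum $n$. By Lemma~\ref{lem:R}, \eqref{eq:eval} and \eqref{eq:shape},
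\[
 \sum_\bs\dim R^\bs=\frac{a^n}{|W|}J_\lambda^{(-b/a)}\Bigl[\frac{kh}a\Bigr]
 =\frac1{|W|}\prod_{(i,j)\in\lambda}(kh-ia-jb)=\frac1{|W|}\prod_{i=1}^n(kh-d_i^*).
\]
By \eqref{eq:chapoton}, this equals $\sum_\bs|\Fac(\bs)|$. So all the inequalities of Proposition~\ref{prop:fibre} are equalities, and all the surjections are isomorphisms. Thus $\FF_W(X)=\FF_W(X;1)$, and \eqref{eq:main} follows from Lemma~\ref{lem:R}.

The Schur positivity of $\FF_W(X;q)$ also follows from Lemma~\ref{lem:R}. Taking the trace of $\zeta=e^{2\pi\mathrm{i}j/h}$ in Proposition~\ref{prop:fibre} and using (L3), we obtain the last assertion of Theorem~\ref{thm:q}.

Finally, we insert \eqref{eq:main} and \eqref{eq:JJ} into \eqref{eq:chains}. Since
\[
 \sum_{j\ge0}z^j\,\se_j\Bigl[\sum_i\kappa_ix_i\Bigr]=\prod_i(1+x_iz)^{\kappa_i},
\]
the coefficient of $x_1^{s_1}\cdots x_{l+1}^{s_{l+1}}$ is \eqref{eq:count}.
\end{proof}

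\begin{example}
Equations \eqref{eq:main} and \eqref{eq:JJ} give
\begin{align*}
 \FF_{D_n}&=\tfrac1{n-1}\bigl((n-2)\se_n+\se_{n-1}\se_1\bigr)[(n-1)X],\\
 \FF_{F_4}&=\tfrac19\bigl(30\se_4+6\se_3\se_1-\se_2^2\bigr)[3X],\\
 \FF_{H_4}&=\tfrac19\bigl(126\se_4+9\se_3\se_1-2\se_2^2\bigr)[3X],\\
 \FF_{E_8}&=\tfrac1{25}\bigl(220\se_8+110\se_7\se_1+40\se_6\se_2+5\se_5\se_3-\se_4^2\bigr)[5X].
\end{align*}
In two variables, the last three have the coefficients
\[
 1,24,55,24,1;\qquad 1,60,158,60,1;\qquad 1,120,1540,6120,9518,6120,1540,120,1,
\]
which are the known Narayana numbers. The coefficient of $x_1\cdots x_8$ in $\FF_{E_8}$ is $5^6\cdot2430=37\,968\,750$, the known number of maximal chains.
\end{example}

\begin{remark}
In type $A_n$, Stanley~\cite{St} identified $\omega\FF_W$ with the characteristic of the action of $\Sy_n$ on parking functions. The module $R$ is an analogue of this representation for every $W$. It is a representation of $\Sy_n$, not of $W$, and it has dimension $n!\,h^n/|W|$.
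\end{remark}

\section{The $M$-triangle of $\NC^{(m)}(W)$}\label{sec:M}

Let $\mu$ be the M\"obius function of $\NC^{(m)}(W)$. The \defn{$M$-triangle} is
\[
 M_W^{(m)}(x,y)\defs\sum_{\pi_1\le\pi_2}\mu(\pi_1,\pi_2)\,x^{\rk(\pi_1)}y^{\rk(\pi_2)}.
\]
With the conventions of \cite[Theorem~4.3]{KM}, the $F$- and the $H$-triangle are
\begin{align*}
 F_W^{(m)}(x,y)&=y^nM_W^{(m)}\Bigl(\frac{y+1}{y-x},\frac{y-x}y\Bigr),\\
 H_W^{(m)}(x,y)&=(xy-x+1)^nM_W^{(m)}\Bigl(\frac y{y-1},\frac{xy-x}{xy-x+1}\Bigr).
\end{align*}
For real $W$, the first counts faces of the generalised cluster complex~\cite{Tz}. For Weyl groups, the second counts dominant regions of the extended Shi arrangement~\cite{Th}.

\begin{corollary}\label{cor:triangles}
The $M$-, $F$- and $H$-triangle of $W$ arise from $\frac{a^n}{|W|}J_\lambda^{(-b/a)}$ by substituting for $\spp_k$ the product of $h/a$ with
\[
 (xy)^k+m(1-y^k),\quad (y+1)^k+m\bigl(y^k-(y-x)^k\bigr),\quad (xy)^k+m\bigl((xy-x+1)^k-(xy-x)^k\bigr),
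\]
respectively.
\end{corollary}

\begin{proof}
We use zeta polynomials, as in the proof of \cite[Theorem~4.2]{KM}. Give a multi-chain $\pi_1\le\cdots\le\pi_{z+1}$ the weight $x^{\rk(\pi_1)}y^{\rk(\pi_{z+1})}$. By \eqref{eq:chains}, the total weight arises from $\FF_W$ by the substitution $\spp_k\mapsto(xy)^k+zmy^k+m$. This is an identity of polynomials in $z$. At $z=-1$, the zeta polynomial of an interval is its M\"obius function. Now \eqref{eq:main} gives the first formula, and the other two follow by homogeneity.
\end{proof}

We turn to the linear factors of the Fu\ss--Narayana numbers. Fomin and Reading~\cite{FR} found such factors case by case, and recorded them by attaching a level to each exponent. Theorem~\ref{thm:main} gives a reason for them. Define the \defn{level} of a cell $(i,j)\in\lambda$ to be
\[
 n+1-\bigl|\{(i',j')\in\lambda\mid i'\ge i,\ j'\ge j\}\bigr|.
\]

\begin{corollary}\label{cor:levels}
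The number of elements of rank $n-k$ in $\NC^{(m)}(W)$ is a polynomial in $m$. It is divisible by $\prod(mh-ia-jb)$, where the product is over the cells $(i,j)\in\lambda$ of level at most $k$.
\end{corollary}

\begin{proof}
For generic $\alpha$ we have $J_\lambda^{(\alpha)}[X+Y]=\sum_{\nu\subseteq\lambda}G_\nu(X)J_\nu^{(\alpha)}(Y)$, with $G_\nu$ homogeneous of degree $n-|\nu|$ \cite[VI.7]{Mac}. Hence the coefficient of $x_1^{n-k}x_2^k$ in $J_\lambda^{(\alpha)}[\frac hax_1+zx_2]$, for a scalar $z$, is
\[
 \sum_{\nu\subseteq\lambda,\ |\nu|=k}G_\nu[h/a]\,J_\nu^{(\alpha)}[z].
\]
This coefficient is a polynomial in $\alpha$ and $z$. A cell of level at most $k$ belongs to every $\nu\subseteq\lambda$ of size $k$. By \eqref{eq:eval}, the coefficient is therefore divisible over $\mathbb Q(\alpha)$ by the product of $z-i+\alpha j$ over these cells. That product is monic in $z$, so the quotient is a polynomial in $\alpha$ as well. We may thus put $\alpha=-b/a$ and $z=mh/a$, and conclude by \eqref{eq:chains} and \eqref{eq:main}.
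\end{proof}

\begin{example}
For real $W$, the numbers $ia+jb+1$ are the exponents. For $E_8$, the exponents $1,7,11,13,17,19,23,29$ receive the levels $1,3,5,5,6,7,7,8$.

The proof of \eqref{eq:main} applies to any diagram whose cells give the codegrees for the values of $a$ and $b$ in Table~\ref{tab}. For $E_7$ there is a second such diagram, with rows of lengths $3,3,1$. Using both, we obtain the levels $1,3,4,5,6,6,7$ for the exponents $1,5,7,9,11,13,17$.
\end{example}

\section{An extension to invariant theory}\label{sec:inv}

In this section $W$ is real, and we prove Theorem~\ref{thm:molien}. For a graded module $G$, we denote its dual by $G^\vee$, and we write $q^jG$ for $G$ with all degrees raised by $j$. The next lemma is due to Saito and Dubrovin~\cite{Sa,Du}.

\begin{lemma}\label{lem:frob}
There is a perfect symmetric $\OO$-bilinear form on $A$ which lowers degrees by $h-2$ and satisfies $(\theta\theta',\theta'')=(\theta,\theta'\theta'')$.
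\end{lemma}

\begin{proof}
The gradients of $f_1,\ldots,f_n$ form a basis of the invariant vector fields. So their Gram matrix equals $\mathsf EB$ for an invertible matrix $B$ over $\OO$. The entry $B_{ij}$ has degree $d_i+d_j-2-h<h$, so $B$ is independent of $f_n$. Hence $B=\partial_n(\mathsf EB)$ is symmetric, and $\mathsf E$ is self-adjoint for the form with matrix $B^{-1}$. It follows that the idempotents $\partial/\partial u_i$ are pairwise orthogonal, which gives the stated identity. The entry $(B^{-1})_{ij}$ has degree $d_i^*+d_j^*-(h-2)$.
\end{proof}

Let $U^\circ\subseteq U$ be the open set on which no root $u_i$ has multiplicity greater than $3$. By (L1), its complement has codimension at least $3$. Therefore
\begin{equation}\label{eq:depth}
 H^0(U^\circ,\OO)=\OO\qquad\text{and}\qquad H^1(U^\circ,\OO)=0 .
\end{equation}
For $y\in U^\circ$, Lemma~\ref{lem:frob} shows that $A_y$ is a product of local Gorenstein algebras of dimension at most $3$. Each of these is of the form $\CC[z]/(z^j)$, so $A_y$ is generated by one element. Locally on $U^\circ$ we thus have $A=\OO[z]/(P)$, with $P$ monic of degree $n$.

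Put $z_i\defs\iota_iz$. These elements generate $M$, and $P=\prod_i(z-z_i)$ by Proposition~\ref{prop:M}. So the universal splitting algebra of $P$ surjects onto $M$. Both are locally free of rank $n!$, and hence they are equal.

We now work with sheaves on $U^\circ$, and we fix $k$ with $0\le k\le n$. Let $M'$ be the subalgebra of $M$ invariant under $\Sy_k\times\Sy_{n-k}$, and let $A'\defs A\otimes M'$. Let $A_1$ and $A_2$ be the images of $A'$ under $(\iota_1,\ldots,\iota_k)$ and $(\iota_{k+1},\ldots,\iota_n)$, respectively. Locally,
\[
 A_1=M'[z]/(P_1),\qquad A_2=M'[z]/(P_2),\qquad P_1=\prod_{i\le k}(z-z_i),\qquad P_2=\prod_{i>k}(z-z_i).
\]
Their duals and exterior powers are taken over $M'$. Let $M^{i,j}$ be the part of $M$ on which the four factors of $\Sy_i\times\Sy_{k-i}\times\Sy_j\times\Sy_{n-k-j}$ act by the sign, trivial, sign and trivial character, respectively. It is a free $\OO$-module.

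\begin{lemma}\label{lem:split}
Over $U^\circ$, there are graded isomorphisms $\wedge^iA_1\otimes_{M'}\wedge^jA_2\cong M^{i,j}$. Moreover, the natural map $\wedge^k_{\OO}A\to\wedge^kA_1$ is an isomorphism of $\OO$-modules.
\end{lemma}

\begin{proof}
We send $\theta_1\wedge\cdots\wedge\theta_i\otimes\theta'_1\wedge\cdots\wedge\theta'_j$ to
\[
 \det(\iota_\rho\theta_\sigma)_{1\le\rho,\sigma\le i}\cdot\det(\iota_{k+\rho}\theta'_\sigma)_{1\le\rho,\sigma\le j}.
\]
Bijectivity is a local question, and by base change we may assume that $z_1,\ldots,z_n$ are indeterminates. The wedge products of $i$ of the elements $1,z,\ldots,z^{k-1}$ are mapped, up to sign, to the Vandermonde determinant in $z_1,\ldots,z_i$ times the Schur polynomials whose shapes fit into an $i\times(k-i)$ rectangle. These Schur polynomials form a basis of the $(\Sy_i\times\Sy_{k-i})$-invariants in $\CC[z_1,\ldots,z_k]$ over the $\Sy_k$-invariants. The same holds for the second factor, and the first claim follows.

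The first claim identifies $\wedge^kA_1$ with $M^{k,0}$. Applied with $n$ in place of $k$, it identifies $\wedge_\OO^kA$ with the same module, compatibly with the natural map.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:molien}]
Let $T_{k,l}\defs(\CC[V]\otimes\wedge^kV\otimes\wedge^lV^*)^W$ be the free $\OO$-module of invariant polynomial tensor fields. For the moment, we give a tensor with coefficients of degree $\delta$ the degree $\delta-k+l$. In this grading, the vector fields on $U$ form the module $q^{-h}A$, and the $1$-forms on $U$ form the module $q^hA^\vee$.

We first describe $T_{k,l}$ in terms of $A_1$ and $A_2$. The kernel of $A'\to A_1$ is locally generated by $P_1$. Its orthogonal complement for the form of Lemma~\ref{lem:frob} is its annihilator, which is generated by $P_2$. This gives an exact sequence
\[
 0\longrightarrow A_1^\vee\longrightarrow A'^\vee\longrightarrow q^{2-h}A_2\longrightarrow0 .
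\]
The element $E$ acts injectively on $A_1^\vee$, and it becomes invertible once $\Delta$ is inverted. We define
\[
 \Omega\defs q^h\bigl(A'^\vee+E^{-1}A_1^\vee\bigr)\subseteq q^hA'^\vee[\Delta^{-1}].
\]
Since $A_1^\vee$ is a subbundle of $A'^\vee$ and $E$ has degree $h$, we obtain an exact sequence
\begin{equation}\label{eq:Omega}
 0\longrightarrow A_1^\vee\longrightarrow\Omega\longrightarrow q^2A_2\longrightarrow0 .
\end{equation}
In particular, $\Omega$ is locally free over $M'$. Put
\[
 \mathcal T_{k,l}\defs\bigl(u_1\cdots u_k\cdot q^{-kh}\wedge^kA_1\bigr)\otimes_{M'}\wedge^l\Omega .
\]
This is a locally free $\OO$-module on $U^\circ$.

We claim that $\mathcal T_{k,l}=T_{k,l}$ on $U^\circ$. Away from the discriminant, the second part of Lemma~\ref{lem:split} identifies $\mathcal T_{k,l}$ with the tensor fields of type $(k,l)$ on $U$. So does the quotient map $V\to U$ for $T_{k,l}$.

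Next consider a point of the discriminant outside $K$. There, exactly one root vanishes, say $u_1$. Near this point $M'$ splits into factors indexed by the $k$-subsets $I$ of $\{1,\ldots,n\}$. On the factor $I$, the module $\Omega$ has the basis $du_i/u_i$ for $i\in I$ and $du_i$ for $i\notin I$. Thus $\mathcal T_{k,l}$ has the basis
\begin{equation}\label{eq:basis}
 \Bigl(\prod_{i\in I\setminus J}u_i\Bigr)\bigwedge_{i\in I}\frac{\partial}{\partial u_i}\otimes\bigwedge_{j\in J}du_j,\qquad|I|=k,\quad|J|=l .
\end{equation}
By (L2), the stabiliser of a preimage in $V$ is generated by a single reflection. The functions $v=\sqrt{u_1},u_2,\ldots,u_n$ are local coordinates on $V$, and the reflection only changes the sign of $v$. In the variable $v$, the invariant tensors are generated by
\[
 1,\qquad v\frac\partial{\partial v}=2u_1\frac\partial{\partial u_1},\qquad v\,dv=\frac12du_1,\qquad\frac\partial{\partial v}\otimes dv=\frac\partial{\partial u_1}\otimes du_1 .
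\]
So \eqref{eq:basis} is a local basis of $T_{k,l}$ as well. By (L1), the discriminant meets $K$ in codimension $2$. Two locally free modules that agree outside codimension $2$ are equal, which proves the claim.

The first tensor factor of $\mathcal T_{k,l}$ is isomorphic to $\wedge^kA_1$ as a graded module, and $\wedge^kA_1\otimes\wedge^{k-i}A_1^\vee\cong\wedge^iA_1$. By \eqref{eq:Omega} and Lemma~\ref{lem:split}, the sheaf $\mathcal T_{k,l}$ therefore has a filtration with quotients
\[
 q^{2j}\wedge^iA_1\otimes\wedge^jA_2\cong q^{2j}M^{i,j},\qquad\text{where }(k-i)+j=l .
\]
These are restrictions of free $\OO$-modules. By \eqref{eq:depth}, taking global sections gives a filtration of $T_{k,l}$ with the quotients $q^{2j}M^{i,j}$.

We now return to the grading by the degree of the coefficients, which multiplies the Hilbert series by $q^{k-l}=q^{i-j}$. So the Hilbert series of $T_{k,l}$ is
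\[
 \sum_{k-i+j=l}q^{i+j}\bigl\langle\ch_qM,\ \se_i\,\sh_{k-i}\,\se_j\,\sh_{n-k-j}\bigr\rangle .
\]
We multiply by $(-s)^k(-t)^l=(-s)^i(-t)^j(st)^{k-i}$, and sum over $k$ and $l$. By Molien's theorem, the result is the left-hand side of Theorem~\ref{thm:molien}. On the other hand, by the Cauchy identity it equals
\[
 \bigl\langle\ch_qM,\ \sh_n[X(1+st-qs-qt)]\bigr\rangle=(\ch_qM)[1+st-qs-qt].
\]
By \eqref{eq:chM}, this is the right-hand side.
\end{proof}

\begin{remark}
For $s=0$, Theorem~\ref{thm:molien} is Solomon's formula~\cite{So}, because $H_W[1-z;q]=\prod_i(1-zq^{d_i^*})$. For coincidental $W$ we have $H_W=\sh_n[X/(1-q^a)]\prod_{i=1}^n(1-q^{ia})$, and the $q$-binomial theorem gives the real case of the product formula in \cite{RSS}.

For $t=q^p$, the left-hand side records the graded multiplicities of the exterior powers of $V$ in the parking space with character $\det(1-q^pw)/\det(1-qw)$. These are the $q$-Kirkman numbers discussed in \cite{RSS}. For every real $W$ and every $p$, they are thus coefficients of a specialisation of one Macdonald polynomial.
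\end{remark}

\begin{remark}
Two questions are left open. Lemma~\ref{lem:frob} uses that $W$ is real, and we do not know a formula like Theorem~\ref{thm:molien} for the non-real groups that are not coincidental. Nor does our method reach the parabolic posets of \cite{KM} with $t>1$, for which we know no analogue of the Lyashko--Looijenga map.
\end{remark}

\end{document}
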